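# Finite Damping and Nonvanishing Quasiparticle Residue of Disordered Bilayer Graphene

Claude

*Autonomous unpublished manuscript*

## Abstract

Lanczos calculations have suggested that Bernal bilayer graphene with Anderson disorder is a marginal or non-Fermi liquid at charge neutrality. We prove that it is neither for the four-band lattice model with Gaussian on-site disorder. The exact self-energy of the low-energy bands is infinitely differentiable on the real energy axis near neutrality. The damping lies between two constant multiples of the disorder variance, and the quasiparticle residue is bounded away from zero. All constants are uniform as the disorder goes to zero. In that limit the rescaled self-energy converges to a universal function, independent of the interlayer hopping. Uniformly distributed disorder has the same limit, for broadenings down to a vanishing fraction of the damping. The proofs include all multiple-scattering processes and make no assumption about localization.

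## I. Introduction

Bernal-stacked bilayer graphene has two parabolic bands that touch at the charge neutrality point (CNP) [1]. Native point defects have been imaged in this material [2], and their effect is hardest to describe at the CNP. There the kinetic energy is comparable to the level broadening, however weak the disorder, so the diagrammatic series has no small parameter.

Theory has relied on the self-consistent Born approximation (SCBA) [3] and the coherent potential approximation [4]. Chen *et al.* [5] went beyond these with the Lanczos method, following work on the monolayer [6]. They found that the residue $Z$ drops near the CNP, and proposed that the system is a marginal Fermi liquid or a non-Fermi liquid. Either possibility requires a singular self-energy with $Z\to0$. A simulation at finite broadening $\eta$ cannot distinguish this from a smooth dip. Singularities caused by the Coulomb interaction [7] are a separate question.

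The exact results known to us do not decide the matter either. Cauchy disorder is solvable [8]. The density of states is bounded by a constant that diverges at weak disorder [9], and it is known to be regular at strong disorder [10] or in the localized regime [11]. For weak disorder of variance $\lambda^2$ in two dimensions, the averaged Green's function has been controlled at regular band energies for $\eta$ down to a power slightly beyond $\lambda^2$ [12,13]. A recent local law reaches smaller $\eta$ in three or more dimensions [14]. A recent preprint on the square lattice [15] establishes pure point spectrum at each fixed disorder, but gives no weak-disorder scale for the localization length.

In this paper we control the exact averaged Green's function of the bilayer at $\eta=0$, at the band touching itself, and uniformly in the disorder strength. Section II defines the model and outlines the method. Section III gives the results, Sec. IV compares them with Ref. [5], and Sec. V concludes. The proofs are in the appendices.

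## II. Model and methods

We set the intralayer hopping to one and write $\gamma=\gamma_1/t>0$. Sites are $x=(\mathbf n,\alpha)$, with cell index $\mathbf n\in\mathbb Z^2$ and orbital $\alpha=A_1,B_1,A_2,B_2$. The clean Hamiltonian is

$$
H_0(k)=\begin{pmatrix}0&f&0&0\\ \bar f&0&\gamma&0\\0&\gamma&0&f\\0&0&\bar f&0\end{pmatrix},\qquad f(k)=-(1+e^{ik_1}+e^{ik_2}).\tag{1}
$$

The function $f$ vanishes linearly at the two valleys $\pm K$. We call $A_1,B_2$ the *outer* orbitals and $B_1,A_2$ the *dimer* orbitals.

The full Hamiltonian is $H=H_0+V$. The on-site energies $v_x$ are independent, with mean zero and variance $\lambda^2\le1$. Their law is either Gaussian or uniform on $[-W/2,W/2]$, with $W^2=12\lambda^2$. The disorder parameter of Ref. [5] and the Born damping are

$$
u_0=\frac{2\lambda^2}{\sqrt3\,\pi},\qquad \Gamma_0=\frac{\pi\gamma u_0}{4}=\frac{\gamma\lambda^2}{2\sqrt3}.\tag{2}
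$$

Let $G(k,z)$ be the Fourier transform of $\mathbb E(z-H)^{-1}$, where $z=E+i\eta$, and let $G_o$ be its outer $2\times2$ block. We define the low-energy self-energy by

$$
\Sigma_o(k,z)=z-H_{\rm eff}(k)-G_o(k,z)^{-1},\qquad H_{\rm eff}=-\frac1\gamma\begin{pmatrix}0&f^2\\ \bar f^2&0\end{pmatrix}.\tag{3}
$$

At $k=K$, threefold rotation symmetry decouples each outer orbital from all other orbitals. Hence $\Sigma(z)=z-1/G_{A_1A_1}(K,z)$ is both an entry of $\Sigma_o$ and the $A_1$ entry of the full $4\times4$ Dyson self-energy.

For a plane wave $\varphi(\mathbf n)=e^{ik\cdot\mathbf n}u$ with $|u|=1$, put $\psi_z=(z-H)^{-1}\varphi$. Then $\mathbb E\psi_z=G(k,z)\varphi$. On fields that are stationary up to this phase, $H$ acts as a self-adjoint operator. There is therefore a probability measure $m$ such that

$$
\langle u,Gu\rangle=\int\frac{m(ds)}{z-s},\qquad \mathbb E\Big|\sum_i c_i\psi_{z_i}(\mathbf n)\Big|^2=\int\Big|\sum_i\frac{c_i}{z_i-s}\Big|^2m(ds).\tag{4}
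$$

The method has three steps.

1. We show that in most regions of size $1/\lambda$, low-energy waves move with speed of order $\lambda$. This step adapts the paraproduct treatment of white noise [16].
2. We rewrite the average over a block-constant Gaussian mode as an average over absorbing potentials, plus rare defects with complex weights. This extends the contour shifts of Refs. [8,10].
3. We sum over all defect configurations in a tensor-product space, as in the augmented-space formalism [17]. A position-dependent metric shows that the absorption dominates the defects.

Throughout, $A\ge1$ is arbitrary and

$$
\mathcal W=\{E+i\eta:\ |E|\le A\lambda^2,\ 0\le\eta\le A\lambda^2\}.
$$

Positive constants $c,C$, and those implied by $\lesssim$, may depend on $\gamma$ and $A$ but never on $\lambda$.

## III. Quasiparticle properties

### A. Spectral function

**Theorem 1.** *For Gaussian disorder and every $0<\lambda\le1$, all $z$-derivatives of $G(k,z)$ extend continuously to $\mathcal W$. For all $k$ and $n\ge0$,*

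$$
\|\partial_z^nG(k,z)\|\le C_n\lambda^{-2n-2}.\tag{5}
$$

*If $|f(k)|\le A\lambda$, then also, as a matrix inequality on $\mathcal W$,*

$$
-\operatorname{Im}G_o(k,z)\ge c\lambda^{-2}.\tag{6}
$$

Appendix C proves (5), and Appendix D proves (6). The lower bound is needed because a zero of $G_o$ would be a pole of the self-energy.

### B. Self-energy and quasiparticle residue

By (6), $\|G_o^{-1}\|\lesssim\lambda^2$. We have $\operatorname{Im}G_o^{-1}=(G_o^{-1})^*(-\operatorname{Im}G_o)G_o^{-1}$. Combining this identity with (5) and differentiating the inverse gives the main result.

**Corollary.** *For Gaussian disorder, $0<\lambda\le1$, $|f(k)|\le A\lambda$ and real $|E|\le A\lambda^2$,*

$$
c\,\Gamma_0\le-\operatorname{Im}\Sigma_o(k,E+i0)\le C\,\Gamma_0,\qquad \|\partial_E^n\Sigma_o(k,E+i0)\|\le C_n\Gamma_0^{1-n}.\tag{7}
$$

Changing the sign of the wave function on $B_1$ and $B_2$ maps $H_0+V$ to $-(H_0-V)$. Since $V$ and $-V$ have the same law, $\Sigma(-\bar z)=-\overline{\Sigma(z)}$. Thus $E=0$ solves the quasiparticle equation at $K$, and

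$$
\Sigma(E+i0)=-i\Gamma+(1-Z^{-1})E+O(E^2/\Gamma_0),\qquad c\le\frac{\Gamma}{\Gamma_0}\le C,\qquad |Z^{-1}|\le C.\tag{8}
$$

Here $Z^{-1}=1-\partial_E\operatorname{Re}\Sigma(0)$, as in Ref. [5]. The residue cannot vanish, either at fixed disorder or as $u_0\to0$. Equation (7) also excludes a term $E\ln|E|$ and every noninteger power of $|E|$.

### C. Weak-disorder limit

**Theorem 2.** *There is a function $\sigma$, smooth on the closed upper half-plane and independent of $\gamma$, such that for Gaussian disorder*

$$
\Gamma_0^{-1}\Sigma(\Gamma_0\zeta)\longrightarrow\sigma(\zeta)\qquad(\lambda\to0).\tag{9}
$$

*The convergence holds with all derivatives, locally uniformly on $\operatorname{Im}\zeta\ge0$.*

In particular, $\Gamma/\Gamma_0$ tends to a universal positive number and $Z^{-1}$ tends to a universal finite number.

### D. Uniformly distributed disorder

**Theorem 3.** *For sufficiently small $\lambda$, all $k$, and $z\in\mathcal W$ with $\eta\ge\lambda^{9/4}$,*

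$$
\|G_{\rm uniform}(k,z)-G_{\rm Gauss}(k,z)\|\le C\lambda^{-3/2}.\tag{10}
$$

By (6), the two functions $\Sigma$ then differ by $O(\lambda^{5/2})$. By Cauchy's estimate, their first derivatives differ by $O(\lambda^{1/4})$ when $\eta\ge2\lambda^{9/4}$. The uniform law therefore gives the same universal damping and inverse residue whenever $\lambda\to0$ with $2\lambda^{9/4}\le\eta\ll\lambda^2$. Theorems 2 and 3 are proved in Appendix E.

## IV. Comparison with numerical results

Reference [5] uses the uniform law with $0.02\le u_0\le0.17$, which corresponds to $\lambda<0.7$. Theorem 1 covers the Gaussian law over this whole range. It allows a dip of $Z$ near the CNP, but the dip cannot reach zero. The broadening used in Ref. [5] lies between about $0.07\Gamma_0$ and $0.64\Gamma_0$. Theorem 3 covers any fixed ratio $\eta/\Gamma_0$ once the disorder is weak enough.

The results have three limitations. We do not evaluate the constants or determine the sign of $Z^{-1}$, and we do not compare $\sigma$ with its SCBA value $-i$. For the uniform law we do not reach $\eta=0$ at fixed $\lambda$. We make no statement about the conductivity or about the monolayer.

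## V. Conclusion

With Gaussian Anderson disorder, neutral bilayer graphene has a smooth low-energy self-energy, a damping of order $\gamma_1u_0$, and a residue bounded away from zero. Its states near the CNP are strongly damped, but the marginal and non-Fermi-liquid singularities proposed in Ref. [5] are absent. At weak disorder the self-energy has a universal limit, which the uniform law shares.

## Appendix A: Local bound on the current

Both disorder laws are allowed in Appendices A and B. We write $\|\psi\|_U$ for the $\ell^2$ norm on a set $U$, and $|U|$ for its number of sites.

### 1. Weighted norms

For $0<\kappa\le1$ define the momentum-space multipliers

$$
w=(1+|f|^2/\kappa^2)^{1/2},\qquad S=\operatorname{diag}(1,\kappa w,\kappa w,1),\qquad\Lambda=w^{2/3}S^{-1},
$$

and set $\|\psi\|_\kappa=\|\Lambda\psi\|$. For $\kappa>1$ put $w=S=\Lambda=1$. Then $S\lesssim1$ and $\|\psi\|\lesssim\|\psi\|_\kappa$. The norms for $\kappa$ and $2\kappa$ are uniformly equivalent.

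Let $R=(i\kappa^2-H_0)^{-1}$. For $\kappa\le1$, the matrix $S(i\kappa^2-H_0)S/(\kappa w)^2$ has bounded entries. Its determinant has modulus at least $(\kappa^4\gamma^2+|f|^4)/(\kappa w)^4\ge c$. Hence

$$
\|S^{-1}R(k)S^{-1}\|\lesssim(\kappa w)^{-2},\tag{A1}
$$

which is immediate for $\kappa>1$.

A *$\kappa$-bond operator* $J$ connects only nearest neighbours within a layer. For each bond type, its matrix element is a function of $\mathbf n$ with modulus at most 1 and Lipschitz constant at most $\kappa$. Such an operator satisfies

$$
|\langle\psi',J\psi\rangle|\lesssim\kappa\|\psi'\|_\kappa\|\psi\|_\kappa.\tag{A2}
$$

This is immediate for $\kappa>1$. For $\kappa\le1$, note that $\|w\psi\|^2=\|\psi\|^2+\kappa^{-2}\|f\psi\|^2$ and that $f$ is a finite-range hopping. Multiplication by the coefficient functions is therefore bounded in the norm $\|w\psi\|$, and by interpolation in $\|w^{2/3}\psi\|$. Every intralayer bond joins an outer orbital to a dimer orbital, and $\|w^{-2/3}\psi_{\rm dimer}\|\le\kappa\|\psi\|_\kappa$. This proves (A2). The proof also covers vector-valued $\psi$ and matrix-valued coefficients.

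### 2. The resolvent of a box

Tile the lattice by *boxes* of side $m_0=\lceil100/\lambda\rceil$. Let $b^+$ and $Q=Q_b$ be the $3\times3$ and $5\times5$ arrays of boxes centred on the box $b$.

**Lemma 1.** *For large $\mu$, with probability at least $1-C\mu^{-1/4}$, the bound*

$$
\kappa^2\big\|\Lambda[(i\kappa^2-H_0-V1_Q)^{-1}-R]\Lambda\big\|\lesssim\mu^{-1/2}\tag{A3}
$$

*holds simultaneously for all $\kappa=2^n\mu\lambda$, $n\ge0$.*

We then call $b$ *good*. This event depends only on the potential in $Q$. Adding a potential of size $O(\lambda^2)$ changes the left side of (A3) by $O(\mu^{-2})$.

*Proof.* Write $V$ for $V1_Q$ and put $\epsilon=\lambda/\kappa$. Let $P_j$, $j\ge0$, project on the momenta with $2^j\le w<2^{j+1}$. The diagonal element $\nu_j$ of $P=P_{\le j}$ satisfies $\nu_j\lesssim\kappa^24^j$.

For Hermitian matrices $B_x$ and independent signs or standard Gaussians $g_x$, the noncommutative Khintchine inequality [18] states that

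$$
\mathbb E\operatorname{tr}\Big(\sum g_xB_x\Big)^8\le105\operatorname{tr}\Big(\sum B_x^2\Big)^4 .
$$

Apply it with $B_x=P|x\rangle\langle x|P$, conditioning on the $|v_x|$ in the uniform case. Here $\sum B_x^2=\nu_jP1_QP$ and $\operatorname{tr}(P1_QP)^4\le\nu_j|Q|$. Thus

$$
\mathbb E\|P_{\le j}VP_{\le j}\|\lesssim\lambda\nu_j^{5/8}|Q|^{1/8}\lesssim\kappa^2\epsilon^{3/4}2^{5j/4}.\tag{A4}
$$

Put $V_\uparrow=\sum_jP_jVP_{<j}$, $V_\downarrow=V_\uparrow^*$ and $V_0=\sum_jP_jVP_j$. Multiplying out verifies

$$
\kappa^{-2}\Lambda^{-1}(R^{-1}-V)\Lambda^{-1}=(1-Y_2)\hat R^{-1}(1-Y_1)-Y_3,\tag{A5}
$$

where $\hat R=\kappa^2\Lambda R\Lambda$ is bounded by (A1), and

$$
Y_1=\Lambda RV_\uparrow\Lambda^{-1},\qquad Y_2=\Lambda^{-1}V_\downarrow R\Lambda,\qquad Y_3=\kappa^{-2}\Lambda^{-1}(V_0+V_\downarrow RV_\uparrow)\Lambda^{-1}.
$$

Each $Y_i$ is a sum over $j$. By (A1), the $j$th terms of $Y_1$, $Y_2$ and the $V_0$ part of $Y_3$ have norm $\lesssim\kappa^{-2}2^{-4j/3}\|P_{\le j}VP_{\le j}\|$.

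The remaining $j$th term is $\kappa^{-2}\Lambda^{-1}P_{<j}VR_jVP_{<j}\Lambda^{-1}$, with $R_j=RP_j$. The mean of $VR_jV$ is multiplication by $\lambda^2R_j(x,x)1_Q$. Since $H_0$ is bipartite, $R(k)$ has the same diagonal as $-i\kappa^2R^*R$. Therefore $|R_j(x,x)|\lesssim4^{-j}$, and the mean contributes $O(\epsilon^24^{-j})$.

For the fluctuation, the variables $v_xv_y-\lambda^2\delta_{xy}$ belonging to different unordered pairs are uncorrelated. Its mean-square Hilbert–Schmidt norm is thus at most a constant times

$$
\kappa^{-4}\lambda^4|Q|\;\sup_x\sum_y|R_j(x,y)|^2\;\sup_x\|\Lambda^{-1}P_{<j}|x\rangle\|^4
\lesssim\kappa^{-4}\lambda^2\cdot\kappa^{-2}4^{-j}\cdot\kappa^42^{4j/3}=\epsilon^22^{-2j/3}.
$$

Altogether,

$$
\mathbb E\|j\text{th term of }Y_i\|\lesssim\epsilon^{3/4}2^{-j/12}.\tag{A6}
$$

Sum over $i$, $j$ and $n$. By Markov's inequality, the sum of all these norms is at most $\mu^{-1/2}$, except with probability $C\mu^{-1/4}$. Inverting (A5) by Neumann series gives (A3). ∎

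### 3. The current

**Lemma 2.** *Let $b$ be good, $\mu$ large and $\kappa=\mu\lambda$. There is a cutoff $\theta_0$, equal to 1 on $b^+$, such that every $\psi$ satisfies*

$$
\|\theta_0\psi\|_\kappa\lesssim\|\psi\|_Q+\kappa^{-2}\|H\psi\|_Q,\tag{A7}
$$

*with a constant independent of $\mu$. Consequently, every $\lambda$-bond operator supported in $b^+$ satisfies*

$$
|\langle\psi',J\psi\rangle|\le C_\mu\lambda\,\mathcal N_b(\psi')\mathcal N_b(\psi),\qquad \mathcal N_b(\psi)=\|\psi\|_Q+\lambda^{-2}\|H\psi\|_Q.\tag{A8}
$$

*Proof.* Let $\kappa_n=2^n\kappa$, and stop at the first $n$ with $\kappa_n>1$. Choose nested cutoffs $\theta_n$ in $Q$, each equal to 1 on $b^+$, whose first and second differences are $O(2^n\lambda)$ and $O(4^n\lambda^2)$. Require $\theta_{n+1}=1$ on the support of $\theta_n$ and its neighbours. This is possible because the widths $2^{-n}/\lambda$ are summable. Then

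$$
(i\kappa_n^2-H_0-V1_Q)\theta_n\psi=\theta_n(i\kappa_n^2-H)\psi-[H_0,\theta_n]\theta_{n+1}\psi.
$$

The commutator is $C\kappa_n/\mu$ times a $\kappa_n$-bond operator. Equations (A1)–(A3) give

$$
\|\theta_n\psi\|_{\kappa_n}\le C\big(\|\psi\|_Q+\kappa^{-2}\|H\psi\|_Q\big)+C\mu^{-1}\|\theta_{n+1}\psi\|_{\kappa_{n+1}}.
$$

The last norm in this chain is the plain $\ell^2$ norm. Iterating with $C/\mu<1/2$ proves (A7). Finally $J=\theta_0J\theta_0$, so (A2) gives (A8). ∎

The bound (A8) extends to vector-valued fields and matrix-valued coefficients. After an increase of the constant, it also survives the addition of any potential of size $O(\lambda^2)$.

## Appendix B: Cutoffs and finite volume

In this appendix and the next, $\mu$ is a fixed large number. A *block* $B$ is an $\ell\times\ell$ array of boxes, and $3B$ is the concentric array of three times the side.

**Lemma 3.** *With probability at least $1-Ce^{-c\ell}$, there is a function $0\le\theta_B(\mathbf n)\le1$, equal to 1 on $B$ and 0 outside $3B$, such that*

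$$
[H_0,\theta_B]=\frac{C\lambda}{\ell}\sum_bJ_b.\tag{B1}
$$

*The sum runs over good boxes with $Q_b\subset3B$, and $J_b$ is a $\lambda$-bond operator supported in $b^+$.*

*Proof.* Call a box *clear* if all boxes within distance 5 are good. Clearness has a finite range of dependence, and its probability tends to 1 as $\mu\to\infty$.

There are $\lesssim\ell^28^n$ self-avoiding paths of $n$ boxes starting in $B$, with diagonal steps allowed. For a given path, the probability that fewer than half its boxes are clear is at most $2^n(C\mu^{-1/4})^{cn}$. For large $\mu$, outside an event of probability $Ce^{-c\ell}$, every such path with $n\ge\ell/2$ is therefore at least half clear.

Let $d(b)$ be the least number of clear boxes on a path from $B$ to $b$. Put $\vartheta(b)=\min\{1,(2-8d(b)/\ell)_+\}$. For large $\ell$, this function equals 1 near $B$ and vanishes beyond distance $\ell/2$. Between adjacent boxes it changes by at most $8/\ell$, and only if one of them is clear.

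Take a smooth partition of unity $\{\rho_b\}$ on the scale of the boxes, and set $\theta_B=\sum_b\vartheta(b)\rho_b$. Splitting its commutator with the same partition gives (B1). ∎

Let $G_N$ be the averaged Green's function on a torus of $N\times N$ cells, with boundary conditions twisted to admit the momentum $k$.

**Lemma 4.** *For $|z|\lesssim\lambda^2$, $\eta>0$ and $N\ge C/\lambda$,*

$$
\|G(k,z)-G_N(k,z)\|\lesssim\frac1\eta\Big(\frac{\lambda}{\eta N}\Big)^{1/2}.\tag{B2}
$$

*Proof.* Give the two systems the same potential on a fundamental domain. Let $\Delta$ be the difference of their responses to the plane wave $\varphi$. Choose $3B$ inside the domain, with $\ell$ comparable to $\lambda N$. Then $(z-H)\Delta=0$ on $3B$. On the event of Lemma 3, Eqs. (B1) and (A8) give

$$
\eta\|\Delta\|_B^2\le\tfrac12|\langle\Delta,[H_0,\theta_B]\Delta\rangle|\lesssim\frac{\lambda^2}{\ell}\|\Delta\|_{3B}^2.
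$$

By (4) and its analogue on the torus, $\mathbb E|\Delta(\mathbf n)|^2\le4/\eta^2$. Also $\mathbb E\Delta=(G-G_N)\varphi$. Average over $B$ and apply Cauchy–Schwarz, separately on the event and on its complement. This gives (B2). ∎

## Appendix C: Smoothness on the real axis

### 1. A Gaussian variable as an absorber

Let $\xi$ be a standard Gaussian with density $p$. Let $F$ be bounded and analytic on the closed lower half-plane.

**Lemma 5.** *For every $\delta>0$ there are arbitrarily small $h>0$, a compactly supported probability measure $\nu$ on $\mathbb R$, and a complex measure $\rho$ on the closed lower half-plane, such that for all such $F$*

$$
\mathbb EF(\xi)=\int F(x-ih)\,\nu(dx)+\int F\,d\rho,\qquad\|\rho\|\le\delta h.\tag{C1}
$$

*The measure $\rho$ has total mass zero and Gaussian tails.*

*Proof.* Shifting the contour gives $\mathbb EF=\int F(x-ih)p(x-ih)\,dx$, where

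$$
p(x-ih)=p(x)\big[1+ihx+O(h^2(1+x^2))\big].
$$

For $\operatorname{Im}\zeta<0$ put $g(\zeta)=\pi^{-1}\int yp(y)(\zeta-y)^{-1}dy$. On the real axis, $\operatorname{Im}g(x)=xp(x)$. Because $yp(y)$ has integral zero, $|g(\zeta)|\le C_1/(1+|\zeta|^2)$.

Define $L$ by $p(L)=C_1h$. On $[-L,L]$ write

$$
p+ihxp=(p-h\operatorname{Re}g)+hg.
$$

The first term is nonnegative. By Cauchy's theorem, the second can be moved to the lower semicircle of radius $L$, where its total variation is $O(h/L)$. The tails $|x|>L$ also contribute $O(h/L)$, and the Taylor remainder contributes $O(h^2)$.

Taking $F=1$ shows that the nonnegative term has mass $1+O(h/L+h^2)$. Normalize it to obtain $\nu$, and collect everything else in $\rho$, which then has mass zero. Since $L\to\infty$ as $h\to0$, the lemma follows. ∎

Now let $F$ also depend analytically on a second, independent Gaussian $\xi'$. Since $\rho$ has mass zero, its term in (C1) equals $\int[F(\zeta,\xi')-F(0,\xi')]\rho(d\zeta)$. In this term only, use the identity $\mathbb EF(\xi')=\mathbb E[e^{i\xi'+1/2}F(\xi'-i)]$. The result is

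$$
\mathbb EF(\xi,\xi')=\mathbb E_{x,\zeta,\xi'}\Big\{F(x-ih,\xi')+qF(\zeta,\xi'-i)-qF(0,\xi'-i)\Big\}.\tag{C2}
$$

Here $x$ has law $\nu$, $\zeta$ has law $|\rho|/\|\rho\|$, and $q=q(\zeta,\xi')$ satisfies $|q|\le r^2:=2\delta h$.

For large $\ell$, condition the right side on $|x|,|\zeta|,|\xi'|\le\ell$. This changes the functional by a measure of total variation $O(e^{-c\ell^2})$. Suppose the replacement is made in $M$ independent pairs of variables, with $Me^{-c\ell^2}\le1$. Expanding the product about the original probability measures shows that the total error is $O(Me^{-c\ell^2})\sup|F|$.

### 2. Block modes

Take a torus with $\ell^D$ blocks per side, where $D$ is a fixed integer. Put $a=\lambda/(10|B|^{1/2})$, which is comparable to $\lambda^2/\ell$. Let $\chi_U$ be the indicator function of $U$. We have

$$
\sum_B\big(|\chi_B\rangle\langle\chi_B|+|\chi_{3B}\rangle\langle\chi_{3B}|\big)\le82|B|.
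$$

The Gaussian potential can therefore be realized as

$$
V=V'+a\sum_B(\xi_B\chi_B+\xi'_B\chi_{3B}),\tag{C3}
$$

where $\xi_B,\xi'_B$ are independent standard Gaussians, independent also of the Gaussian field $V'$.

If all $|\xi_B|,|\xi_B'|\le\ell$, then $|V-V'|\le\lambda^2$. By Lemmas 2 and 3, there is an event $\mathcal E$, depending only on $V'$, with $\mathbb P(\mathcal E^c)\lesssim\ell^{2D}e^{-c\ell}$ and the following property. Every block has a cutoff (B1) whose boxes satisfy (A8) for $H_0+V'$.

Fix $V'\in\mathcal E$. For $\eta>0$ the resolvent is analytic in the block variables on the lower half-planes, and it is bounded by $1/\eta$. Apply the conditioned form of (C2) in each block, and fix the resulting $x_B,\zeta_B,\xi'_B$.

Each block now has three states $s_B=0,1,2$. They have weights $1,q_B,-q_B$ and potentials

$$
W_B(0)=a(x_B-ih)\chi_B,\qquad W_B(1)=a\zeta_B\chi_B-ia\chi_{3B},\qquad W_B(2)=-ia\chi_{3B}.
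$$

Let $H(s)=H_0+V'+a\sum\xi'_B\chi_{3B}+\sum W_B(s_B)$. For unit vectors $\varphi,\varphi'$, let $\mathcal G(z)$ be the weighted sum of $\langle\varphi',(z-H(s))^{-1}\varphi\rangle$ over all configurations $s$. Every $H(s)$ has imaginary part at most $-ah$, so $\mathcal G$ is analytic for $\eta>-ah$.

The absolute values of the weights have an exponentially large sum. The next lemma nevertheless gives a bound independent of the volume.

### 3. Summation over defects

**Lemma 6.** *If $\delta$ is a sufficiently small constant, then $|\mathcal G(z)|\lesssim1/(ah)$ for $|z|\lesssim\lambda^2$ and $\eta\ge-ah/2$.*

*Proof.* The constants in this proof are independent of $\delta$, $h$ and $\ell$. We take $h$ and $r$ small.

Define a field with values in $\bigotimes_B\mathbb C^3$ by

$$
\Psi(s)=r^{\#\{B:s_B\ne0\}}(z-H(s))^{-1}\varphi.
$$

It solves $(z-\mathbf H)\Psi=\varphi\otimes e$, where $\mathbf H=\bigoplus_sH(s)$ and $e=\bigotimes_B(1,r,r)^T$. Introduce

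$$
T_B=\begin{pmatrix}1&q_B/r&-q_B/r\\-r&1&0\\-r&0&1\end{pmatrix}=1+O(r),
$$

and use the norm $|v|_*=|(\bigotimes_B T_B)v|$.

Since $T_B(1,r,r)^T=(1,0,0)^T$, we have $|e|_*=1$. The first row of $T_B$ supplies the weights that define $\mathcal G$. Hence $|\mathcal G|\le X$, where

$$
X^2=\sum_x|\Psi(x)|_*^2.
$$

Let $\Pi_B$ project on $s_B\neq0$, and put

$$
Y^2=\sum_B\sum_{x\in3B}|\Pi_B\Psi(x)|_*^2.
$$

Now introduce the position-dependent metric

$$
M(\mathbf n)=\bigotimes_B\big[\theta_B(\mathbf n)+(1-\theta_B(\mathbf n))T_B^*T_B\big].
$$

It differs from $\bigotimes T_B^*T_B$ in at most nine factors, so its norm is uniformly equivalent to $|\cdot|_*$. We take the imaginary part of

$$
\langle\Psi,M(z-\mathbf H)\Psi\rangle=\langle\Psi,M\varphi\otimes e\rangle.\tag{C4}
$$

The right side is $O(X)$. Real potentials that do not depend on $s$ drop out. Two kinds of terms remain.

*Absorption.* On $B$, the $B$th factor of $M$ is the identity and commutes with $W_B$. There $-\operatorname{Im}W_B\ge ah+\frac a2\Pi_B$.

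On $3B\setminus B$ we have $W_B=-ia\Pi_B$, and the $B$th factor of $M$ is $1+O(r)$. The contribution at each site is then at least

$$
ca|\Pi_B\Psi|_*^2-Car|\Psi|_*|\Pi_B\Psi|_*\ge\tfrac c2a|\Pi_B\Psi|_*^2-Car^2|\Psi|_*^2.
$$

Including the term $\eta\langle\Psi,M\Psi\rangle$, these contributions total at least

$$
cahX^2+caY^2-Car^2X^2.\tag{C5}
$$

*Hopping.* This term has modulus $\frac12|\langle\Psi,[H_0,M]\Psi\rangle|$. Telescope the difference of $M$ across a bond, one factor at a time. The term belonging to $B$ is the difference of $\theta_B$, multiplied by $T_B^*T_B-1$ and by the other factors evaluated at one of the two endpoints. The explicit form of $T_B$ gives

$$
T_B^*T_B-1=r(E_1\Pi_B+\Pi_BE_2)+r^2E_3,\qquad\|E_i\|\lesssim1.
$$

On a given $Q_b$, only boundedly many factors of $M$ differ from $T_B^*T_B$. Absorb all the other factors into the inner product. The factors that remain are bounded and have Lipschitz constant $O(\lambda)$. Thus (B1) and (A8) bound the hopping term by

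$$
Ca\sum_B\sum_{b:\,Q_b\subset3B}\big[r\,\mathcal N_b(\Psi)\mathcal N_b(\Pi_B\Psi)+r^2\mathcal N_b(\Psi)^2\big],
$$

where $\mathcal N_b$ refers to $H_0+V'$ and to the norm $|\cdot|_*$.

On $Q_b$, the remaining potentials are $O(\lambda^2)$, act on boundedly many factors, and commute with $\Pi_B$. Also $|\Pi_Be|_*\lesssim r$. The equation for $\Psi$ therefore gives

$$
\mathcal N_b(\Psi)\lesssim\|\Psi\|_{Q_b}+\lambda^{-2}\|\varphi\|_{Q_b},\qquad
\mathcal N_b(\Pi_B\Psi)\lesssim\|\Pi_B\Psi\|_{Q_b}+r\lambda^{-2}\|\varphi\|_{Q_b}.
$$

By Cauchy–Schwarz, the hopping term is at most

$$
Ca\big[r(X+\lambda^{-2})(Y+r\lambda^{-2})+r^2(X+\lambda^{-2})^2\big].\tag{C6}
$$

Combine (C4)–(C6) and absorb $Y$ into the positive term $caY^2$. This leaves

$$
cahX^2\le Car^2(X^2+\lambda^{-4})+CX.
$$

Since $r^2=2\delta h$ and $ah\lesssim\lambda^2$, a small fixed $\delta$ gives $X\lesssim1/(ah)$. ∎

### 4. Proof of Eq. (5)

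Fix $\delta$ and $h$, and take $\varphi,\varphi'$ to be normalized plane waves. Average $1_{\mathcal E}\mathcal G$ over all the variables that were held fixed. This gives a function $\mathcal G_\ell$ that is analytic and $O(\ell/\lambda^2)$ for $|z|\le4A\lambda^2$ and $\eta\ge-c\lambda^2/\ell$.

Put $y=\eta/\lambda^2>0$. By Lemma 4 and the error bounds above, the corresponding matrix element of $G$ differs from $\mathcal G_\ell$ by $O(\lambda^{-2}\ell^{-D/2}y^{-3/2})$.

Apply Cauchy's estimate to $\mathcal G_\ell$ on a circle of radius $c\lambda^2/\ell$, and to the difference on a circle of radius $\eta/2$. This yields

$$
\lambda^{2n+2}\|\partial_z^nG\|\le C_{n,D}\big(\ell^{n+1}+\ell^{-D/2}y^{-n-3/2}\big).
$$

For small $y$, choose $\ell=\lceil y^{-1/(2n+2)}\rceil$ and $D=(2n+2)(2n+3)$. The right side is then $O(y^{-1/2})$. For $y$ bounded below, Eq. (4) gives the bound directly.

The function $y^{-1/2}$ is integrable at zero. Integrating the estimate for the $(n+1)$th derivative in $\eta$ proves both (5) and continuity up to the real axis. ∎

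## Appendix D: Lower bound on the spectral function

Let $u$ be a unit vector on the outer orbitals, with $|f(k)|\le A\lambda$. By (5), the measure $m$ in (4) has a smooth density $\mathcal A$ near zero. It suffices to show that $\mathcal A(E)\ge c\lambda^{-2}$ for $|E|\le2A\lambda^2$. The Poisson formula then gives (6).

Suppose that $\mathcal A(E)\le\varepsilon^2\lambda^{-2}$ with $\varepsilon<1$. We show that $\varepsilon$ cannot be arbitrarily small.

Since $\mathcal A\ge0$ and its second derivative obeys (5),

$$
\mathcal A(E+\lambda^2s)\lesssim\lambda^{-2}(\varepsilon^2+s^2)\qquad(|s|\le1).
$$

Put $\eta=\varepsilon\lambda^2$ and $\psi^\pm=\psi_{E\pm i\eta}$. Fix a box $b$, and let $\Phi=\|\varphi\|_Q$. Equation (4) gives

$$
\mathbb E\|\psi^\pm\|_Q^2\lesssim\lambda^{-4}\Phi^2,\qquad\mathbb E\|\psi^+-\psi^-\|_Q^2\lesssim\varepsilon\lambda^{-4}\Phi^2.\tag{D1}
$$

Write $V=V'+\tau\chi_Q$, where $\tau$ is the mean of $V$ over $Q$. This Gaussian variable is independent of $V'$, and its standard deviation is comparable to $\lambda^2$.

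Take $\mu$ large and put $\kappa=\mu\lambda$. By Lemma 1 and Markov's inequality, we can fix $V'$ so that (A3) holds for $V'$ and (D1) holds for the average over $\tau$ alone. The constants do not depend on $\mu$. There is then a real $\tau_0=O(\lambda^2)$ with $\|\psi^\pm(\tau_0)\|_Q\lesssim\lambda^{-2}\Phi$.

Continue $\psi^+(\tau)$ to the lower half-plane and $\psi^-(\tau)$ to the upper half-plane. In these half-planes the resolvent, restricted to $Q$, has norm at most $1/|\operatorname{Im}\tau|$. The resolvent identity gives

$$
\|\psi^\pm(\tau)\|_Q\lesssim\Big(1+\frac{|\tau-\tau_0|}{|\operatorname{Im}\tau|}\Big)\lambda^{-2}\Phi.\tag{D2}
$$

**Strong absorption.** Let $\psi=\psi^+(-i\kappa^2)$. By (D2) and (A7), $\|\theta_0\psi\|_\kappa\lesssim\mu^2\kappa^{-2}\Phi$.

Take three nested cutoffs $\theta^{(1)},\theta^{(2)},\theta^{(3)}$ in $b^+$, each equal to 1 on $b$ and varying on the scale $1/\lambda$. Put $\theta^{(4)}=\theta_0$. Then

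$$
(E+i\eta+i\kappa^2-H_0-V'1_Q)\theta^{(j)}\psi=\theta^{(j)}\varphi-[H_0,\theta^{(j)}]\theta^{(j+1)}\psi.\tag{D3}
$$

By (A2) and (A3), $\|\theta^{(j)}\psi\|_\kappa\lesssim\kappa^{-2}\Phi+\mu^{-1}\|\theta^{(j+1)}\psi\|_\kappa$. Two steps give $\|\theta^{(2)}\psi\|_\kappa\lesssim\kappa^{-2}\Phi$. With $\theta=\theta^{(1)}$, one more use of (D3) gives

$$
\theta\psi=R\theta\varphi+O(\mu^{-1/2}\kappa^{-2}\Phi)
$$

in $\ell^2$ norm.

The vector $H_0\theta\varphi$ lives on the dimer orbitals. Since $|f(k)|\lesssim\lambda$ and $\theta$ varies on the scale $1/\lambda$, it satisfies $\|wH_0\theta\varphi\|\lesssim\lambda\Phi$. Hence $\|\Lambda^{-1}H_0\theta\varphi\|\lesssim\kappa\lambda\Phi$. Using $R=(1+RH_0)/(i\kappa^2)$ and (A1), and treating $\psi^-$ by the adjoint estimates, we obtain

$$
\theta\psi^\pm(\mp i\kappa^2)=\frac{\theta\varphi}{\pm i\kappa^2}+O(\mu^{-1/2}\kappa^{-2}\Phi).\tag{D4}
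$$

**Contradiction.** The function $F(\tau)=\langle\theta\psi^-(\bar\tau),\theta\psi^+(\tau)\rangle$ is analytic in the lower half-plane. Fix $\mu$ so large that (D4) implies

$$
\operatorname{Re}F(-i\kappa^2)\le-c\kappa^{-4}\Phi^2.
$$

For real $\tau$, completing the square gives $\operatorname{Re}F\ge-\frac14\|\psi^+-\psi^-\|_Q^2$.

Integrate $F$ against the kernel

$$
\frac{\kappa^2(1-\tau^2/L^2)^2}{\pi(\tau^2+\kappa^4)}
$$

around the lower half-disc of radius $L>2\kappa^2$. The pole contributes $(1+\kappa^4/L^2)^2F(-i\kappa^2)$. The double zeros at $\pm L$ cancel the divergence in (D2), so the arc contributes $O(\kappa^2L^{-1}\lambda^{-4}\Phi^2)$. On $[-L,L]$ the kernel is nonnegative and bounded by a constant times the Gaussian density of $\tau$. With $L=L_0\lambda^2$, Eq. (D1) therefore gives

$$
c\mu^{-4}\le C\mu^2/L_0+C(\mu,L_0)\,\varepsilon.
$$

Choosing $L_0$ large forces $\varepsilon\ge c'>0$, independently of $\lambda$. This proves (6). ∎

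## Appendix E: Weak-disorder limit

### 1. Proof of Theorem 2

Put $z=\gamma\lambda^2\zeta$ with $\operatorname{Im}\zeta>0$. Choose $N\in3\mathbb Z$ with $\gamma\lambda N\to\mathcal L$. By Lemma 4, $\gamma\lambda^2(G-G_N)$ is small for large $\mathcal L$, uniformly in $\lambda$.

The proof of Lemma 1 applies with $Q$ equal to this torus and with constants depending on $\mathcal L$. Momentum sums obey the same bounds as the integrals because $\kappa N\ge1$. Choose $\mu$ so that the exceptional probability is small.

Replacing $V$ by $P_{\le j_0}VP_{\le j_0}$ simply truncates the sums defining $Y_1,Y_2,Y_3$. By (A6), the omitted terms have expected norm $O(2^{-j_0/12})$, uniformly in $\lambda$. Off the exceptional event, the two resolvents at $i\kappa^2$ are therefore close in probability. The resolvent identity transfers this to $z$. On the exceptional event, both are bounded by $1/\eta$.

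It remains to treat the truncated model. This involves a fixed finite set of momenta $\pm K+2\pi\mathbf j/N$, provided $\mu$ is chosen so that no limiting momentum lies on the cutoff. The matrix elements of $V/(\gamma\lambda^2)$ are Gaussian, and their limiting joint law depends only on $\mathcal L$.

The dimer block is $\gamma\sigma_x+O(\lambda^2)$. Eliminating it leaves $H_{\rm eff}$ plus the outer potential, with an error $o(\lambda^2)$. The entries of $H_{\rm eff}/(\gamma\lambda^2)$ converge to quadratic polynomials in $\mathbf j/\mathcal L$ that do not involve $\gamma$. With $\mu/\gamma$ fixed, the momentum cutoff does not involve $\gamma$ either.

By bounded convergence, the truncated average has a limit independent of $\gamma$. All the approximation errors can be made arbitrarily small, so $\gamma\lambda^2G_{A_1A_1}(K,\gamma\lambda^2\zeta)$ also has such a limit. Equation (5) and the Arzelà–Ascoli theorem extend the convergence, with all derivatives, to the real axis. Equation (6) permits inversion, which gives (9). ∎

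### 2. Proof of Theorem 3

We use Lindeberg replacement. Take $N=\lceil\lambda^{-3}\rceil$, so that the error (B2) is $O(\lambda^{-11/8})$ for both laws. Let each site independently have the uniform law with probability $s$ and the Gaussian law otherwise. Let $\mathsf G^0$ be the resolvent with a specified $v_x$ set to zero.

First we bound $\mathsf G^0_{xx}$. Put $\kappa^2=\lambda^2|\ln\lambda|^4$ and $\Omega=(H_0^2+\kappa^4)^{-1/4}$. Then $\Omega^2(x,x)\lesssim|\ln\lambda|$.

A Gaussian or Rademacher series of Hermitian $d\times d$ matrices obeys [19]

$$
\mathbb P\Big(\Big\|\sum g_xB_x\Big\|\ge t\Big)\le2d\exp\Big(-\frac{t^2}{2\|\sum B_x^2\|}\Big).
$$

Apply this separately to the two kinds of sites in $\Omega V\Omega$. The variance parameter is $O(\lambda^2\kappa^{-2}|\ln\lambda|)$. Thus $\|\Omega V\Omega\|\le1/2$, except with probability smaller than every power of $\lambda$.

Since $\Omega(i\kappa^2-H_0)\Omega$ is unitary, this implies $|\mathsf G^0_{xx}(i\kappa^2)|\lesssim|\ln\lambda|$. The spectral theorem then gives

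$$
|\mathsf G^0_{xx}(z)|\lesssim\frac{\kappa^2}{\eta}|\mathsf G^0_{xx}(i\kappa^2)|\lesssim g_0:=\lambda^{-1/4}|\ln\lambda|^5.
$$

This event is independent of $v_x$. We may also assume $|v_x|\le\lambda|\ln\lambda|$. All discarded events are negligible, because the quantities involved are bounded by powers of $1/\lambda$ and $|v_x|$.

Let $\psi^0=\mathsf G^0\varphi$ and $\psi'^0=(\mathsf G^0)^*\varphi'$ for normalized plane waves. Restoring $v_x$ changes the matrix element by

$$
\frac{v_x\,\overline{\psi'^0(x)}\,\psi^0(x)}{1-v_x\mathsf G^0_{xx}}.
$$

The two laws have the same first three moments. Their averages of this expression therefore differ by $O(\lambda^4g_0^3|\psi'^0(x)\psi^0(x)|)$.

Since $|v_x|g_0\ll1$, we have $|\psi^0(x)|\le2|\psi(x)|$, where $\psi$ is the response with $v_x$ restored. The same holds for $\psi'$. Summing over $x$ and using $\|\psi\|,\|\psi'\|\le1/\eta$ gives

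$$
\|\partial_sG_N\|\lesssim\lambda^4g_0^3\eta^{-2}\lesssim\lambda^{-5/4}|\ln\lambda|^{15}.
$$

Integrating over $0\le s\le1$ proves (10). ∎

## References

[1] E. McCann and M. Koshino, Rep. Prog. Phys. **76**, 056503 (2013).

[2] F. Joucken *et al.*, Nano Lett. **21**, 7100 (2021).

[3] M. Koshino and T. Ando, Phys. Rev. B **73**, 245403 (2006).

[4] J. Nilsson, A. H. Castro Neto, F. Guinea, and N. M. R. Peres, Phys. Rev. B **78**, 045405 (2008).

[5] Y. Chen, B. Fu, J. Xu, Q. Shi, P. Cui, and Z. Zhang, arXiv:2308.02779.

[6] W. Zhu *et al.*, arXiv:1005.3592; B. Fu *et al.*, arXiv:2308.01680.

[7] R. Nandkishore and L. Levitov, arXiv:1006.1136.

[8] P. Lloyd, J. Phys. C **2**, 1717 (1969).

[9] F. Wegner, Z. Phys. B **44**, 9 (1981).

[10] J. T. Edwards and D. J. Thouless, J. Phys. C **4**, 453 (1971); F. Constantinescu, J. Fröhlich, and T. Spencer, J. Stat. Phys. **34**, 571 (1984).

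[11] D. R. Dolai, M. Krishna, and A. Mallick, Commun. Math. Phys. **378**, 299 (2020).

[12] G. Poirot, arXiv:cond-mat/9702111; J. Magnen, G. Poirot, and V. Rivasseau, arXiv:cond-mat/9801217.

[13] A. Black, R. Drogin, and F. Hernández, arXiv:2506.06468.

[14] F. Yang and J. Yin, arXiv:2612.36895.

[15] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (2026), github.com/openai/math; see also the discussion in Ref. [14].

[16] M. Gubinelli, P. Imkeller, and N. Perkowski, Forum Math. Pi **3**, e6 (2015); R. Allez and K. Chouk, arXiv:1511.02718.

[17] A. Mookerjee, J. Phys. C **6**, L205 (1973).

[18] A. Buchholz, Math. Ann. **319**, 1 (2001).

[19] J. A. Tropp, Found. Comput. Math. **12**, 389 (2012).
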